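\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title{Hyperbolicity of Aubry-Mather Cantor sets for typical twist maps and around a perturbed point-vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}
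\maketitle

\begin{abstract}
We prove that, for a typical twist map, an Aubry-Mather set with irrational rotation number is either an invariant curve or a uniformly hyperbolic Cantor set. This holds for any prescribed rotation number, and simultaneously for all rotation numbers outside a set of Hausdorff dimension at most $1/2$. The typical maps form a residual and prevalent set, in every class of regularity from $\cC^2$ to analytic. For these maps we also obtain Greene's residue criterion at the same rotation numbers, and the completeness of Aubry's devil's staircase where there are no invariant curves. The results apply to the advection around a periodically perturbed point-vortex, even if only irrotational perturbations are allowed.
\end{abstract}

\section{Introduction}

A point-vortex immersed in a time-periodic background flow moves a passive particle $\zeta\in\mathbb C$ according to a Hamiltonian system with streamfunction
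\begin{equation}\label{Ham}
\Psi(t,\zeta)=\ln|\zeta|+p(t,\zeta).
\end{equation}
When $p=0$ the particles describe circles, and they turn faster as they get closer to the vortex. This twist survives the perturbation. It was used in \cite{OOT,LT} to obtain invariant curves by KAM theory. Mar\`o and Ortega \cite{MO} used it to obtain an Aubry-Mather set $\cM_\alpha$ for every large rotation number $\alpha$. If $\alpha$ is irrational, $\cM_\alpha$ is a curve or a Cantor set. Their paper ends by asking how to distinguish the two cases and when the curves break.

These questions are not particular to the vortex. For general twist maps there is a conjectural answer, which goes back to the work of Greene \cite{Gr} and Aubry \cite{Au}: the Cantor set that replaces a broken curve should be hyperbolic. Two well known statements belong to this picture. The first is Greene's residue criterion, according to which the curve is broken exactly when the approximating periodic orbits are exponentially unstable. The second is the completeness of the devil's staircase: in a range without invariant curves, the derivative of the minimal average action should grow only by jumps at the rational numbers.

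Hyperbolicity is known for strong potentials \cite{Go}. For generic maps, Le Calvez \cite{LC} proved it for an open and dense set of rotation numbers. That set is made of small neighborhoods of the rationals. His result gives no control on its measure and does not reach a prescribed Diophantine number such as the golden mean. Contreras, Figalli and Rifford \cite{CFR} proved generic hyperbolicity of Aubry sets on surfaces, for a fixed cohomology class and in the $\cC^2$ topology of potentials. As for Greene's criterion, the existence of a curve implies that the residues do not grow exponentially. This is due to MacKay \cite{Mk2} and Falcolini and de la Llave \cite{FL} for smooth curves, and to Arnaud and Berger \cite{AB} in general. To the best of our knowledge, the converse was available only where hyperbolicity was already known or assumed.

In this paper we prove the conjectural picture for typical maps, with no assumption on the size of the nonlinearity. Any countable set of rotation numbers can be prescribed, with no arithmetic condition, and the remaining exceptions have Hausdorff dimension at most $1/2$. The perturbations can be taken in small classes, such as analytic potentials or, for the vortex, analytic irrotational flows.

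The starting point is that a Cantor set misses an arc. Hence there is a periodic potential whose derivative has a constant sign on it. Adding $\lambda$ times this potential pushes all the minimal orbits in the same direction, so that they become monotone functions of $\lambda$. By the maximal inequality, for most $\lambda$ they respond weakly to a further push. We show that a weak response forces two minimal orbits with the same itinerary to approach each other very fast. The response then gives a positive supersolution of the Jacobi equation, and hyperbolicity follows.

The comparison of a bulk response with a boundary energy is in the spirit of Aizenman and Wehr \cite{AW}. Random forces were used to prove hyperbolicity of minimizers in \cite{EKMS}. There an independent force acts at each time, while here there is a single parameter.

Section \ref{sec:state} contains the statements. In Section \ref{sec:est} we compare minimal configurations for different values of $\lambda$. Section \ref{sec:hyp} is devoted to hyperbolicity and Section \ref{sec:stair} to the staircase. In Section \ref{sec:vortex} we check that the vortex problem fits in this setting. The main theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:conclu} discusses what remains open. A lemma on Jacobi operators is left to the Appendix.

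\section{Statement of the problem and main results}\label{sec:state}

We begin with general twist maps. Let $\TT=\RR/\ZZ$. By a \textit{generating function} we mean $h\in\cC^3(\RR^2)$ such that
\[
h(x+1,x'+1)=h(x,x'),\qquad \sup\partial_{12}h<0 .
\]
It defines a $\cC^2$ exact symplectic twist map $\Phi(x,Y)=(x',Y')$ of $\TT\times\RR$ through $Y=-\partial_1h(x,x')$ and $Y'=\partial_2h(x,x')$. An \textit{invariant curve} is an invariant graph of a continuous function on $\TT$.

A configuration $x=(x_i)_{i\in\ZZ}$ is \textit{minimal} if each of its finite segments minimizes the action $\sum h(x_i,x_{i+1})$ with fixed ends. The pairs $(x_i,x_{i+1})$ are its \textit{bonds}. The minimal configurations with rotation number $\alpha$ give a compact invariant set $\cA_\alpha\subset\TT\times\RR$. For irrational $\alpha$, the \textit{Aubry-Mather set} $\cM_\alpha$ is the set of recurrent points of $\cA_\alpha$. It is either an invariant curve, on which $\Phi$ is topologically conjugate to a rotation, or a Cantor set.

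The average action $\beta(\alpha)$ of these configurations is a convex function, so that $\beta''$ is a positive measure. The \textit{residue} of an orbit of period $q$ is $R=(2-\operatorname{tr}D\Phi^q)/4$. The word \textit{hyperbolic}, applied to a compact set, always means uniformly hyperbolic.

\begin{definition}
Let $\cX$ be a separable Fr\'echet space. A subset is \textit{negligible} if it is contained in a countable union of closed sets $F_n$ with the following property: for some $w_n\neq0$, every line parallel to $w_n$ meets $F_n$ in a set of zero Lebesgue measure. A property holds for \textit{typical} $v$ if it holds outside a negligible set.
\end{definition}

The complement of a negligible set is residual, and it is prevalent in the sense of \cite{HSY}. The next definition describes the perturbations that we need. We write $D_w$ for the derivative with respect to $v\in\cX$ in the direction $w$.

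\begin{definition}\label{defrich}
Let $\cU\subset\cX$ be open and let $A\subset\RR$ be an open interval. A family $(h_v)_{v\in\cU}$ of generating functions is \textit{rich} on $A$ if:
\begin{itemize}
\item[i)] $v\mapsto h_v$ is continuous for the $\cC^2$ convergence on compact sets and, for each $w\in\cX$, the derivatives $D_w\partial_jh_v(x,x')$, $j=1,2$, exist and are continuous in $(v,x,x')$;
\item[ii)] given $v_0\in\cU$, an increasing lift $\gamma$ of a circle homeomorphism with rotation number in $A$, and a compact interval $J$ of length less than $1$, there are $w\in\cX$, $\eta>0$ and a convex open neighborhood $\cV$ of $v_0$ such that, for $v\in\cV$,
\begin{equation}\label{push}
D_w\partial_1h_v\le-1,\quad D_w\partial_2h_v\le0\quad\mbox{on }\ \Omega=\{(x,x'):x\in J+\ZZ,\ |x'-\gamma(x)|\le\eta\}.
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $(h_v)_{v\in\cU}$ be rich on $A$ and let $S\subset\RR$ be countable. For typical $v\in\cU$ there is a set $\cE\subset A\setminus S$ of Hausdorff dimension at most $1/2$ such that the following hold.
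\begin{itemize}
\item[a)] Every irrational $\alpha\in A\setminus\cE$ satisfies one of the two alternatives:
\begin{itemize}
\item[(C)] $\cM_\alpha$ is an invariant curve;
\item[(H)] $\cM_\alpha$ is a hyperbolic Cantor set, and no invariant curve has rotation number $\alpha$.
\end{itemize}
\item[b)] For such $\alpha$, let $R_n$ be the residues of any sequence of minimal periodic orbits with rotation numbers $s_n/q_n\to\alpha$. In case (C), $\limsup|R_n|^{1/q_n}\le1$. In case (H), $|R_n|^{1/q_n}\to e^{\chi}>1$, where $\chi$ is the positive Lyapunov exponent of $\cM_\alpha$.
\item[c)] The set $\cB$ of those $\alpha\in A$ that are not the rotation number of an invariant curve is open and contains $A\cap\QQ$. Moreover, $\beta''(\cB\setminus\QQ)=0$.
\end{itemize}
\end{theorem}

Part b) is Greene's criterion, and the last assertion of c) is the completeness of the staircase. The simplest rich families are given by potentials.

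\begin{corollary}\label{pot}
Let $h$ be any generating function. Let $\cX$ be $\cC^r(\TT)$ with $r=3,4,\dots,\infty$, or the space of real periodic functions that are holomorphic in a given strip and continuous on its closure. Then the conclusions of Theorem \ref{main} hold, with $A=\RR$, for $h(x,x')+V(x)$ and typical $V\in\cX$.
\end{corollary}

Indeed, \eqref{push} holds for any trigonometric polynomial $w$ with $w'\le-1$ on $J$.

\medskip
We now turn to the vortex, that is, to the system
\begin{equation}\label{sys}
\dot\zeta_1=\partial_{\zeta_2}\Psi,\qquad\dot\zeta_2=-\partial_{\zeta_1}\Psi,\qquad\zeta=\zeta_1+i\zeta_2\ne0,
\end{equation}
in a disk centered at the origin, with $\Psi$ as in \eqref{Ham}. We keep the hypotheses of \cite{MO}. The function $p$ is $1$-periodic in $t$ and has continuous spatial derivatives up to order three. Also, the origin is a zero of order $4$. This means that $p=T_4+\tilde p$, where $T_4$ is a homogeneous quartic with $\cC^1$ coefficients and the spatial derivatives of $\tilde p$ of order $m\le3$ are $O(|\zeta|^{5-m})$. Under these hypotheses the Poincar\'e map is an exact symplectic twist map near the vortex. The sets $\cM_\alpha$ and the function $\beta$ are then defined for $\alpha$ larger than some $\bar\alpha(p)$; see Section \ref{sec:vortex}.

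\begin{theorem}\label{vortex}
Let $\cX$ be a separable Banach space of such perturbations, whose norm dominates the uniform norms of the spatial derivatives up to order three. Suppose that $\cX$ contains $\psi(t)\operatorname{Im}P(\zeta)$ for every real trigonometric polynomial $\psi$ and every complex polynomial $P$ divisible by $\zeta^4$. Let $S\subset\RR$ be countable. Then, for typical $p\in\cX$, the Poincar\'e map of \eqref{sys} satisfies the conclusions of Theorem \ref{main} with $A=(\bar\alpha(p),\infty)$.
\end{theorem}

\begin{remark}
One can take for $\cX$ a space of analytic irrotational flows $p=\operatorname{Im}(\zeta^4g(t,\zeta))$, with $g$ holomorphic. In case (C) the generalized quasi-periodic solutions of \cite{MO} are classical. In case (H) they are of saddle type, and their initial conditions form a set of Hausdorff dimension zero \cite{Mk1}. For typical analytic $p$ both cases occur in every neighborhood of the vortex, the first by \cite{OOT} and the second by parts a) and c).
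\end{remark}

\section{Some estimates on the minimal configurations}\label{sec:est}

We will use the following classical facts, for which we refer to \cite{Ba,MF}.
\begin{itemize}
\item[(M1)] A minimal configuration $x$ has a rotation number $\alpha$, and $|x_j-x_i-(j-i)\alpha|<1$. Each translate $(x_{i+k}-n)_i$ is equal to $x$, strictly above it, or strictly below it. It is above if $k\alpha>n$ and below if $k\alpha<n$.
\item[(M2)] If the generating functions converge locally uniformly, a pointwise limit of minimal configurations is minimal and the rotation numbers converge.
\item[(M3)] For irrational $\alpha$, the minimal configurations with rotation number $\alpha$ are totally ordered and $\cA_\alpha$ is uniquely ergodic. There is an invariant curve with rotation number $\alpha$ if and only if $\cA_\alpha$ projects onto $\TT$.
\item[(M4)] The orbits on an invariant curve are minimal. The rotation numbers of invariant curves form a closed set.
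\item[(M5)] The least action of a segment $x_0,\dots,x_q$ with $x_q=x_0+s$ is $q\beta(s/q)$. It is attained by a periodic minimal configuration.
\end{itemize}
By (M2) and the persistence of invariant cone fields, the hyperbolicity of $\cA_\alpha$ is an open condition on the pair $(v,\alpha)$.

Take $\cV$, $w$, $\Omega$ as in Definition \ref{defrich}, and translate the $x$ axis so that $J\subset(0,1)$. Consider a segment $\{v+\lambda w:\lambda\in\Lambda\}$ whose closure lies in $\cV$, where $\Lambda$ is a bounded open interval, and write $h_\lambda$ for $h_{v+\lambda w}$. A configuration is \textit{confined} if all its bonds lie in $\Omega$. Its \textit{code} is the sequence $n_i=\fl{x_i}$. A \textit{window} of length $L$ is a set of indices $[k,k+L]$. The letters $C,c$ denote positive constants that do not depend on the configurations or on the windows.

\begin{lemma}\label{compare}
Let $\lambda_1<\lambda_2$ in $\Lambda$. Let $x$ and $y$ be confined minimal configurations of $h_{\lambda_1}$ and $h_{\lambda_2}$ respectively, and put $u_i=(x_i-y_i)_+$. Suppose that $x,y$ have the same code on $[k,l]$ and that $u_k+u_{k+1}\le D$, $u_{l-1}+u_l\le D$. Then
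\begin{equation}\label{cacc}
\sum_{k<i<l}u_i\le C\Big(\frac{D^2}{\lambda_2-\lambda_1}+D\Big).
\end{equation}
If $x,y$ have the same code on $\ZZ$, then $x\le y$.
\end{lemma}

\begin{proof}
Let $\varepsilon=\lambda_2-\lambda_1$ and $g=h_{\lambda_2}-h_{\lambda_1}$. For $k<i<l$, replace $x_i$ by $\min(x_i,y_i)$ and $y_i$ by $\max(x_i,y_i)$. By minimality, the sum of the two actions does not decrease. We estimate its variation bond by bond.

Let $k<i<l-1$ and put $e=(x_i,x_{i+1})$, $f=(y_i,y_{i+1})$. With $\wedge,\vee$ taken coordinatewise, the variation is
\[
\big[h_{\lambda_1}(e\wedge f)+h_{\lambda_1}(e\vee f)-h_{\lambda_1}(e)-h_{\lambda_1}(f)\big]+\big[g(e\vee f)-g(f)\big].
\]
The first bracket is not positive, because $\partial_{12}h_{\lambda_1}<0$. The points $e,f$ lie in the same component of $\Omega$. Since $\gamma$ is increasing, this component contains $e\vee f$, together with a path from $f$ to $e\vee f$ along which both coordinates are nondecreasing. To obtain the path, truncate the graph of $\gamma$ at the heights of the two points and add vertical segments at the ends. By \eqref{push}, the second bracket is at most $-\varepsilon u_i$.

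On the bond $(k,k+1)$ the variation vanishes if $u_{k+1}=0$. Otherwise it equals
\[
-\int_{y_k}^{x_k}\!\!\int_{y_{k+1}}^{x_{k+1}}\partial_{12}h_{\lambda_1}+g(y_k,x_{k+1})-g(y_k,y_{k+1})\le Cu_ku_{k+1}+C\varepsilon u_{k+1}.
\]
The bond $(l-1,l)$ is analogous. Adding up and using $u_{l-1}\le D$, we obtain \eqref{cacc}.

If the codes agree on $\ZZ$, then \eqref{cacc} with $D=2$ shows that $u$ is summable. We can therefore let $k\to-\infty$, $l\to\infty$ with $D\to0$, and $u=0$.
\end{proof}

Next we describe the possible codes. Given an irrational $\alpha'$, a code is \textit{$\alpha'$-admissible} on a window if
\[
|n_i-n_j-(i-j)\alpha'|<1\quad\mbox{for all $i,j$ in the window.}
\]
In this case, choosing the index $j$ in the window that maximizes $n_j-j\alpha'$, we have
\begin{equation}\label{word}
n_i=n_j+\fl{(i-j)\alpha'}\quad\mbox{for all $i$ in the window.}
\end{equation}

\begin{lemma}\label{codes}
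Let $x$ be minimal with rotation number $\alpha$ and let $L\ge1$. There are irrational numbers $\alpha'$, arbitrarily close to $\alpha$, such that the code of $x$ is $\alpha'$-admissible on every window of length $L$.
\end{lemma}

\begin{proof}
If $\alpha$ is irrational, take $\alpha'=\alpha$. If $\alpha=s/q$, take $\alpha'$ very close to $\alpha$, larger than $\alpha$ if $x_q-s\ge x_0$ and smaller otherwise. By (M1), for $|k|\le L$ and all integers $j,n$,
\[
k\alpha'\ge n\ \Longrightarrow\ x_{j+k}-n\ge x_j .
\]
If $|i-j|\le L$ and $(i-j)\alpha'\ge n_i+1-n_j$, we would get $x_i\ge n_i+1$, which is absurd. Exchanging $i$ and $j$ gives the other inequality.
\end{proof}

\section{A hyperbolicity theorem for monotone families}\label{sec:hyp}

We keep the previous setting and add the following hypothesis on a bounded open interval $I$:
\begin{equation}\label{gap}
\begin{array}{c}\mbox{for every $\lambda\in\Lambda$, the minimal configurations of $h_\lambda$}\\ \mbox{with rotation number in $I$ are confined.}\end{array}
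\end{equation}
Let $\cN(\lambda)$ be the set of $\alpha\in I$ such that $\cA_\alpha$ is not hyperbolic for $h_\lambda$.

\begin{theorem}\label{line}
Under hypothesis \eqref{gap}:
\begin{itemize}
\item[i)] for every $\alpha\in I$, we have $\alpha\notin\cN(\lambda)$ for almost every $\lambda$;
\item[ii)] for almost every $\lambda$, the upper box dimension of $\cN(\lambda)$ is at most $1/2$.
\end{itemize}
\end{theorem}

We first introduce some reference configurations. For irrational $\alpha\in I$, let $a(\alpha,\lambda)$ be the smallest minimal configuration of $h_\lambda$ with rotation number $\alpha$ and $a_0>0$. It exists by (M2), (M3) and \eqref{gap}. Its code is
\[
\fl{a_i(\alpha,\lambda)}=\fl{i\alpha}.
\]
Indeed, if $i\alpha\ge n$ then $a_i-n\ge a_0>0$. If $i\alpha<n$, the corresponding translate of $a$ is smaller than $a$, so that $a_i-n<0$. Since the code does not depend on $\lambda$, Lemma \ref{compare} shows that each $a_i(\alpha,\lambda)$ is nondecreasing in $\lambda$.

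A \textit{cell of order $L$} is a component of the set obtained by removing from $I$ the fractions with denominator at most $L$. The integers $\fl{i\alpha}$, $|i|\le L$, are constant on each cell $F$ of order $L$. We choose an irrational $\alpha_F\in F$ and define
\[
m_F(\lambda)=\sum_{|i|\le L}a_i(\alpha_F,\lambda).
\]
Fix $\delta\in(0,1)$. We say that $F$ is \textit{stiff} at $\lambda$ if
\begin{equation}\label{stiff}
m_F(\lambda+\varepsilon)-m_F(\lambda-\varepsilon)\le L^{2-\delta}\varepsilon\qquad\mbox{whenever }\varepsilon>0,\ \lambda\pm\varepsilon\in\Lambda.
\end{equation}
The function $m_F$ is nondecreasing and its total increment is at most $2L+1$. By Vitali's covering lemma,
\begin{equation}\label{maximal}
\operatorname{meas}\{\lambda\in\Lambda:F\mbox{ is not stiff at }\lambda\}\le CL^{\delta-1}.
\end{equation}

The following lemma is the main step of the paper. Put $N=\lceil12/\delta\rceil+1$.

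\begin{lemma}\label{key}
For every $\lambda\in\Lambda$ there is $L_*$ with the following property. Let $L_0\ge L_*$ and $\alpha\in I$. If all the cells of orders $3L_0,3^2L_0,\dots,3^NL_0$ that have $\alpha$ in their closure are stiff at $\lambda$, then $\alpha\notin\cN(\lambda)$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\lambda$ and $\delta$. Let $\bar x$ be a minimal configuration of $h_\lambda$ with rotation number $\alpha$. Its Jacobi operator is
\begin{equation}\label{jacobi}
(\cH\xi)_i=d_i\xi_i-b_i\xi_{i+1}-b_{i-1}\xi_{i-1},
\end{equation}
where $b_i=-\partial_{12}h_\lambda(\bar x_i,\bar x_{i+1})>0$ and $d_i=\partial_{22}h_\lambda(\bar x_{i-1},\bar x_i)+\partial_{11}h_\lambda(\bar x_i,\bar x_{i+1})$. By the theorem of Aubry, MacKay and Baesens \cite{AMB}, a compact invariant set is hyperbolic if the Jacobi operators of its orbits have uniformly bounded inverses on $\ell^2(\ZZ)$. It is thus enough to bound $\cH$ from below by a positive constant independent of $\bar x$.

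Apply Lemma \ref{codes} to $\bar x$ with length $3^NL_0$. We take $\alpha'\in I$ so close to $\alpha$ that the cells of orders $3L_0,\dots,3^NL_0$ containing $\alpha'$ have $\alpha$ in their closure. These cells are stiff.

\medskip
\noindent\textit{Step 1: configurations with the same code are close.} We say that $(x,y)$ is a \textit{pair} on a window if
\begin{itemize}
\item $x$ is minimal for $h_{\lambda_1}$ and $y$ is minimal for $h_{\lambda_2}$, for some $\lambda_1\le\lambda\le\lambda_2$ in $\Lambda$, and both have rotation number in $I$;
\item on the window they have the same code, and this code is $\alpha'$-admissible.
\end{itemize}
A pair on a window is also a pair on any smaller window. Define
\[
D_L=\sup\ \min_{0\le i<L}\big[(x_i-y_i)_++(x_{i+1}-y_{i+1})_+\big]\le2,
\]
where the supremum is over all pairs on $[0,L]$. By translation, any other window of length $L$ gives the same number.

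Suppose that the cell $F$ of order $3L$ containing $\alpha'$ is stiff, and let $(x,y)$ be a pair on $[0,3L]$. With $j$ as in \eqref{word} and $\varepsilon>0$ small, put
\[
z^\pm_i=n_j+a_{i-j}(\alpha_F,\lambda\pm\varepsilon).
\]
On $[0,3L]$ these configurations have the same code as $x$ and $y$. By monotonicity and \eqref{stiff},
\begin{equation}\label{zz}
z^-\le z^+,\qquad\sum_{i=0}^{3L}(z_i^+-z_i^-)\le CL^{2-\delta}\varepsilon.
\end{equation}
Now $(x,z^+)$ and $(z^-,y)$ are pairs, and in each of them the two parameters differ by at least $\varepsilon$. For each of these pairs, the definition of $D_L$ provides a bond in $[0,L]$ and a bond in $[2L,3L]$ to which Lemma \ref{compare} applies with $D=D_L$. Hence
\begin{equation}\label{xz}
\sum_{i=L}^{2L}\big[(x_i-z_i^+)_++(z_i^--y_i)_+\big]\le C\Big(\frac{D_L^2}{\varepsilon}+D_L\Big).
\end{equation}
We add \eqref{zz} and \eqref{xz} and choose $\varepsilon=D_LL^{\delta/2-1}$, which is allowed for large $L$. If $D_L=0$ we let $\varepsilon\to0$ instead. The result is
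\[
\sum_{i=L}^{2L}(x_i-y_i)_+\le CL^{1-\delta/2}D_L .
\]
Since the minimum does not exceed the average, $D_{3L}\le CL^{-\delta/2}D_L$.

We apply this inequality $N-1$ times, starting from $L_0$. From now on $L=3^{N-1}L_0$. Since $(N-1)\delta/2\ge6$, for $L_0$ large we obtain
\begin{equation}\label{small}
D_L\le L^{-5}.
\end{equation}

\noindent\textit{Step 2: a positive supersolution.} The cell of order $3L$ containing $\alpha'$ is stiff, so we can use \eqref{zz} and \eqref{xz} once more, with $x=y=\bar x$ and $\varepsilon=L^{-5}$. Put $\varphi=(z^+-z^-)/\varepsilon$. By \eqref{small},
\begin{equation}\label{phi}
0\le\varphi_i\le CL^{2-\delta},\qquad|z_i^\pm-\bar x_i|\le CL^{-3}\qquad(L\le i\le2L).
\end{equation}
Let $E_i(z)=\partial_2h_\lambda(z_{i-1},z_i)+\partial_1h_\lambda(z_i,z_{i+1})$. The configurations $z^\pm$ are confined and solve the Euler-Lagrange equation of $h_{\lambda\pm\varepsilon}$. Therefore \eqref{push} gives $E_i(z^+)\ge\varepsilon$ and $E_i(z^-)\le-\varepsilon$. The differential of $E$ at $\bar x$ is $\cH$, and $h_\lambda\in\cC^3$. Using \eqref{phi} we get, for $L<i<2L$,
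\[
2\le\frac{E_i(z^+)-E_i(z^-)}{\varepsilon}=(\cH\varphi)_i+O(L^{-3}L^{2-\delta}).
\]
Thus $(\cH\varphi)_i\ge1$ at these sites if $L_0$ is large.

The same construction can be made on every window of length $L$. Lemma \ref{app} in the Appendix gives
\[
\cH\ge cL^{\delta-2}-CL^{-2}\ge L^{-2}
\]
for $L_0\ge L_*$, where $L_*$ does not depend on $\alpha$ or $\bar x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
Let $Z_n(\lambda)$ be the union of the closures of the cells of orders $3^{n+1},\dots,3^{n+N}$ that are not stiff at $\lambda$. Lemma \ref{key} says that, for every $\lambda$,
\begin{equation}\label{incl}
\cN(\lambda)\subset Z_n(\lambda)\quad\mbox{for all large }n.
\end{equation}
Distinct fractions with denominator at most $L$ are at least $L^{-2}$ apart. Hence an interval $U$ of length at most $9^{-n}$ meets the closures of a bounded number of cells of these orders. By \eqref{maximal},
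\begin{equation}\label{prob}
\operatorname{meas}\{\lambda:U\cap Z_n(\lambda)\ne\emptyset\}\le C\,3^{n(\delta-1)},
\end{equation}
with $C$ depending on $\delta$. Taking $U=\{\alpha\}$, the Borel-Cantelli lemma gives i).

Now cover $I$ by $C9^n$ intervals of length $9^{-n}$. By \eqref{prob}, the number of those that meet $Z_n(\lambda)$ has integral at most $C3^{n(1+\delta)}$ over $\Lambda$. For almost every $\lambda$, this number is therefore at most $3^{n(1+2\delta)}$ for all large $n$. The upper box dimension of $\cN(\lambda)$ is then at most $1/2+\delta$. Letting $\delta\to0$ along a sequence we obtain ii).
\end{proof}

\section{The devil's staircase}\label{sec:stair}

We estimate the convexity of $\beta$ by cutting a periodic orbit into two shorter ones. Surgeries of this kind go back to Mather \cite{Ma}. The exponential flatness of the action at hyperbolic rotation numbers appears, for geodesic flows, in \cite{KS}.

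An irreducible fraction $s/q$ with $q\ge2$ has Farey parents $s_1/q_1<s/q<s_2/q_2$. They satisfy $s=s_1+s_2$, $q=q_1+q_2$ and $sq_1-s_1q=1$. Define
\[
U_{s/q}=\Big[\frac sq-\frac1{2q^2},\frac sq+\frac1{2q^2}\Big],\qquad\ell_{s/q}=\min\{q_1,q_2,\fl{q^{1/4}}\}.
\]
By Hurwitz's theorem, every irrational number belongs to infinitely many $U_{s/q}$.

Given a generating function $h$, let $x$ be a minimal configuration with $x_{i+q}=x_i+s$, and put $y_i=x_{i+q_1}-s_1$ and $u=y-x$. By (M1), $u$ is positive. It is $q$-periodic, and its sum over a period is $sq_1-s_1q=1$.

\begin{lemma}\label{surgery}
For $s/q$ in a bounded set,
\[
\beta''(U_{s/q})\le\frac{C}{q\,\ell_{s/q}},\qquad\beta''(U_{s/q})\le Cq\min_iu_i .
\]
\end{lemma}

\begin{proof}
The function $\min(q_1\alpha-s_1,s_2-q_2\alpha)_+$ is at least $1/(2q)$ on $U_{s/q}$. Its integral with respect to $\beta''$ is
\[
\Delta=q_1\beta(s_1/q_1)+q_2\beta(s_2/q_2)-q\beta(s/q).
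\]
Hence $\beta''(U_{s/q})\le2q\Delta$.

Let $1\le\ell\le\min(q_1,q_2)$ and $0=t_0\le\dots\le t_\ell=1$. The segment equal to $y_i-t_iu_i$ on $[0,\ell]$ and to $x_i$ on $[\ell,q_1]$ advances by $s_1$. The segment equal to $x_i+t_iu_i$ on $[0,\ell]$ and to $y_i$ on $[\ell,q_2]$ advances by $s_2$. The actions of $x$ on $[0,q_1]$ and of $y$ on $[0,q_2]$ add up to $q\beta(s/q)$. Writing $W$ for the action on $[0,\ell]$, (M5) gives
\[
\Delta\le W(x+tu)+W(y-tu)-W(x)-W(y).
\]
For $\ell=1$ the right hand side is at most $Cu_0u_1\le Cu_0$. Since the origin of the indices is arbitrary, this proves the second inequality.

For the first one take $\ell=\ell_{s/q}$, and choose the origin so that $\sigma=u_0+\dots+u_\ell\le(\ell+1)/q$. Let $\cH$ be the Jacobi operator \eqref{jacobi} of $x$. By Taylor's formula, the right hand side equals
\[
\sum_{0\le i<\ell}b_iu_iu_{i+1}(t_{i+1}-t_i)^2-\sum_{0<i<\ell}t_i(1-t_i)u_i(\cH u)_i+O(\sigma^3).
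\]
Both $x$ and $y$ solve the Euler-Lagrange equation. Hence $(\cH u)_i=O(\sigma^2)$ for $0<i<\ell$, and the second sum is $O(\sigma^3)$. Take $t_{i+1}-t_i$ proportional to $1/(u_iu_{i+1})$. By H\"older's inequality, the first sum is at most
\[
C\Big(\sum_{0\le i<\ell}\frac1{u_iu_{i+1}}\Big)^{-1}\le C\frac{\sigma^2}{\ell^3}.
\]
Thus $\Delta\le C(\ell^{-1}q^{-2}+\ell^3q^{-3})\le C\ell^{-1}q^{-2}$.
\end{proof}

\begin{lemma}\label{hypstair}
If $\cA_\alpha$ is hyperbolic, then $\beta''(I'\setminus\QQ)=0$ for some open interval $I'\ni\alpha$.
\end{lemma}

\begin{proof}
Choose $I'$ such that the union of the sets $\cA_{\alpha'}$, $\alpha'\in\overline{I'}$, is a compact hyperbolic set. Two orbits in it that stay sufficiently close for $|i|\le n$ are at distance $O(e^{-cn})$ at time $0$. Let $s/q\in I'$. Since $u$ has sum $1$ over a period, the number of indices in a period where it exceeds a fixed small constant is bounded. So the orbits of $x$ and $y$ stay close during $cq$ consecutive iterates, and $\min u_i\le Ce^{-cq}$. By Lemma \ref{surgery}, $\sum_{s/q\in I'}\beta''(U_{s/q})<\infty$. The Borel-Cantelli lemma concludes the proof.
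\end{proof}

\begin{lemma}\label{excstair}
In the setting of Theorem \ref{line}, $\beta_\lambda''(\cN(\lambda))=0$ for almost every $\lambda$.
\end{lemma}

\begin{proof}
By Theorem \ref{line} i), for almost every $\lambda$ the set $\cN(\lambda)$ contains no rational number. Fix $\delta<1/4$ and define $n(q)$ by $3^{n(q)}\le q<3^{n(q)+1}$. Let $T(\lambda)$ be the sum of $1/(q\,\ell_{s/q})$ over the fractions such that $U_{s/q}$ meets $Z_{n(q)}(\lambda)$. The denominators $q_1,q_2$ determine $s/q$ modulo $1$. Hence \eqref{prob} gives
\[
\int_\Lambda T(\lambda)\,d\lambda\le C\sum_qq^{\delta-2}\big(q^{3/4}+\ln q\big)<\infty .
\]
If $T(\lambda)<\infty$, then \eqref{incl} and Lemma \ref{surgery} show that the intervals $U_{s/q}$ meeting $\cN(\lambda)$ have summable $\beta''_\lambda$-measures. Each irrational point of $\cN(\lambda)$ lies in infinitely many of them.
\end{proof}

\section{The richness property for the vortex problem}\label{sec:vortex}

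We use the coordinates $x=-\arg\zeta/2\pi$ and $Y=-|\zeta|^2/2$. In the variables $(\theta,r)$ of \cite{MO} they read $x=\theta/2\pi$ and $Y=-1/(4r)$. Let $\Phi_p$ be the Poincar\'e map of \eqref{sys}. By \cite[Lemmas 3.1 and 5.1, Theorem 6.1]{MO}, it is a $\cC^2$ exact symplectic map near the vortex. Moreover, $\partial_Yx'>0$ there, and $x'-x\to+\infty$ uniformly as $Y\to0$.

Let $K=\TT\times[Y_1,Y_2]$ and let $A$ be a bounded open interval. We denote by $\cU(K,A)$ the set of $p\in\cX$ such that $\Phi_p$ is defined near $K$, $\partial_Yx'>0$ on $K$, and
\[
x'-x<\inf A-2\ \mbox{ if }Y=Y_1,\qquad x'-x>\sup A+2\ \mbox{ if }Y=Y_2 .
\]
This set is open. For every $p$ there is $\bar\alpha(p)$ such that each $\alpha>\bar\alpha(p)$ lies in some $A$ with $p\in\cU(K,A)$. Here $K$ is taken in the twist region just described, and $K,A$ have rational endpoints.

Put $\Sigma_j=\{\operatorname{dist}(x'-x,A)\le j\}$. For $p\in\cU(K,A)$ the map $\Phi_p$ has a $\cC^3$ generating function $h_p$ near $\Sigma_2$, which we normalize by its value at one point. It can be extended to $\RR^2$ by \cite[Lemma 4.2]{MO}, and the extension becomes $\cC^3$ after smoothing outside $\Sigma_2$. By (M1), the bonds of minimal configurations with rotation number in $A$ lie in $\Sigma_1$, and so do the bonds of invariant curves. In particular, by (M5), the periodic minimal orbits and the function $\beta$ on $A$ do not depend on the extension. The same is true of $\cM_\alpha$, which is the support of the limit of the periodic minimal measures.

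Fix $p_0\in\cU(K,A)$ and an extension $\tilde h_{p_0}$. Take a smooth function $\vartheta(x'-x)$ equal to $1$ on $\Sigma_1$ and supported in $\Sigma_2$. For $p$ near $p_0$,
\[
\tilde h_p=\tilde h_{p_0}+\vartheta\,(h_p-h_{p_0})
\]
is a generating function, and it agrees with $h_p$ on $\Sigma_1$.

\begin{lemma}\label{richvortex}
The family $(\tilde h_p)$ is rich on $A$.
\end{lemma}

\begin{proof}
Condition i) follows from the differentiable dependence of the flow on $p$. Let $p$, $\gamma$, $J$ be as in condition ii). The graph of $\gamma$ lies in the interior of $\Sigma_1$. The points $(x,-\partial_1h_p(x,\gamma(x)))$, $x\in J$, form a Jordan arc $\Gamma$ in the punctured disk, because $J$ has length less than $1$. Differentiating the identity $\Phi_p(x,-\partial_1h_p)=(x',\partial_2h_p)$ in the direction $w$, we find
\[
D_w\Phi_p=(D_w\partial_1h_p)\,\partial_Y\Phi_p+(D_w\partial_2h_p)\,(0,1).
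\]
By the twist condition, the two vectors on the right form a basis. It is thus enough to show that $D_w\Phi_p$ can approximate uniformly on $\Gamma$ any continuous vector valued function. Indeed, we can then make both coefficients close to $-2$ on $\Gamma$, and \eqref{push} follows by continuity.

Take $w=\psi(t)\operatorname{Im}P(\zeta)$. Its velocity field is $\psi(t)\overline{P'(\zeta)}$. If $\phi_{s,t}$ is the flow of \eqref{sys} from time $s$ to time $t$, then in Cartesian coordinates
\[
D_w\Phi_p(\zeta)=\int_0^1\psi(t)\,D\phi_{t,1}(\phi_{0,t}\zeta)\,\overline{P'(\phi_{0,t}\zeta)}\,dt .
\]
Let $\psi$ run over the Fej\'er kernels centered at $t=1/2$. The integral converges, uniformly on $\Gamma$, to $D\phi_{1/2,1}\overline{P'}$ evaluated on the arc $\phi_{0,1/2}(\Gamma)$. By Mergelyan's theorem \cite[Theorem 20.5]{Ru}, the polynomials are dense in the space of continuous complex functions on a Jordan arc. Since our arc does not contain the origin, the polynomials $P'$ divisible by $\zeta^3$ are dense as well.
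\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1: irrational rotation numbers without invariant curves.} Suppose that $h_{v_0}$ has no invariant curve with irrational rotation number $\alpha_0\in A$. By (M3), the minimal configurations with this rotation number lie in $\operatorname{int}J+\ZZ$ for some compact interval $J$ of length less than $1$. Their bonds form the graph of an increasing map. Linear interpolation extends it to a lift $\gamma$ of a circle homeomorphism with rotation number $\alpha_0$. Take $\cV$, $w$, $\Omega$ from Definition \ref{defrich}. By (M2), after shrinking $\cV$ there is an interval $I\ni\alpha_0$ in $A$ such that \eqref{gap} holds on every segment of $\cV$ parallel to $w$.

Choose a compact neighborhood $I_0\subset I$ of $\alpha_0$. For $v\in\cV$, let $\cN_0(v)$ be the set of $\alpha\in I_0$ such that $\cA_\alpha$ is not hyperbolic. It is compact and depends upper semicontinuously on $v$. The measure $\beta_v''$ depends weakly continuously on $v$. Denote by $\mathsf H^d_\infty$ the Hausdorff content. For $\alpha\in S$, rational $d>1/2$ and $m\ge1$, the sets
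\[
\{v:\alpha\in\cN_0(v)\},\qquad\{v:\mathsf H^d_\infty(\cN_0(v))\ge1/m\},\qquad\{v:\beta''_v(\cN_0(v))\ge1/m\}
\]
are then closed in $\cV$. By Theorem \ref{line} and Lemma \ref{excstair}, they meet each line parallel to $w$ in a null set. So they are negligible.

Countably many of the products $\cV\times\operatorname{int}I_0$ cover all the pairs $(v_0,\alpha_0)$ under consideration. Hence, for typical $v$, there is a set $\cE_0\subset A\setminus S$ with
\[
\dim_H\cE_0\le1/2,\qquad\beta''(\cE_0)=0,
\]
such that $\cA_\alpha$ is hyperbolic for every irrational $\alpha\in\cB\setminus\cE_0$. For these $\alpha$, alternative (H) holds. Together with Lemma \ref{hypstair}, this also proves that $\beta''(\cB\setminus\QQ)=0$.

\medskip
\noindent\textit{Step 2: Cantor sets contained in invariant curves.} For each open arc $G\subset\TT$ with rational endpoints, fix a smooth periodic function $B_G\ge0$ that is positive exactly on $G$. The family $h_v(x,x')+B_G(x)$ is rich too. For typical $v$, Step 1 applied to it gives an exceptional set $\cE_G$. Let $\cE$ be the union of $\cE_0$ and all the sets $\cE_G$. It avoids $S$ and has Hausdorff dimension at most $1/2$.

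Suppose that $\alpha$ is irrational and that $\cM_\alpha$ is a Cantor set contained in an invariant curve. We claim that $\alpha\in\cE$. By Arnaud and Berger \cite{AB}, a $\cC^2$ twist map has no hyperbolic measure on an invariant curve with irrational rotation number. So $\cM_\alpha$ is not hyperbolic. Take $G$ with closure inside a gap of the projection of $\cM_\alpha$. The configurations of $\cM_\alpha$ remain minimal for $h_v+B_G$, and the map does not change near $\cM_\alpha$. Thus the new set $\cA_\alpha$ is not hyperbolic.

It remains to see that the new map has no invariant curve with rotation number $\alpha$. Otherwise it would have a minimal configuration $y$ with this rotation number and $y_0\in G$. By (M3), $y$ lies between the configurations $x<x^+$ of $\cM_\alpha$ that bound the gap, and $\sum(x_i^+-x_i)\le1$. Hence $y$ is asymptotic to $x$ in both directions. Let $W$ and $W_G$ be the old and the new action on $[-n,n]$. As $n\to\infty$,
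\[
W_G(y)\le W_G(x)+o(1)=W(x)+o(1)\le W(y)+o(1)\le W_G(y)-B_G(y_0)+o(1),
\]
a contradiction. So $\alpha\in\cE_G$, and a) is proved.

\medskip
\noindent\textit{Step 3: residues.} In case (C) the assertion of b) is proved in \cite{AB}. In case (H), for large $n$ the periodic orbits lie in a compact hyperbolic set that contains $\cA_\alpha$. On this set the logarithm of the expansion along the unstable direction is continuous. By (M2) and (M3), the orbits equidistribute to the unique invariant probability measure of $\cA_\alpha$. Their exponents therefore converge to $\chi>0$, which gives b).

\medskip
\noindent\textit{Step 4: rational rotation numbers.} Suppose that $h_v$ has an invariant curve with rotation number $s/q\in A$, and let $\gamma$ be the lift of the induced circle map. There is an interval $J$, with rational endpoints and length less than $1$, such that uncountably many orbits of $\gamma$ stay in $J+\ZZ$. If all points are periodic, it is enough to remove a very short arc from the circle. Otherwise, we remove a small part of a wandering interval.

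These orbits are minimal by (M4). They have only countably many codes, because each sequence $k\mapsto n_{i+kq}-ks$ is monotone and bounded. Hence two of them have the same code.

For each $J$, the pairs $(v,\gamma)$ form a separable metric space. So we can select countably many triples $(\cV,w,\Omega)$ from Definition \ref{defrich} such that, for each pair, one of them has $v\in\cV$ and the graph of $\gamma|_J$ inside $\Omega$. Fix one triple, one of the countably many possible codes, and $m\ge1$. Consider the set of $v\in\cV$ having two confined minimal configurations $x,y$ with this code and $y_0-x_0\ge1/m$. By (M2), it is closed in $\cV$. On a line parallel to $w$, the last assertion of Lemma \ref{compare} shows that the intervals $(x_0,y_0)$ belonging to different parameters are disjoint. So the set meets the line in at most $m$ points, and it is negligible.

We conclude that $A\cap\QQ\subset\cB$ for typical $v$. Finally, $\cB$ is open by (M4), and c) is proved.
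\end{proof}

\begin{proof}[Proof of Theorem \ref{vortex}]
There are countably many sets $\cU(K,A)$ with rational endpoints. Each of them is covered by countably many open sets on which Lemma \ref{richvortex} applies. We use Theorem \ref{main} on all of these and take the union of the negligible sets. For each remaining $p$, we take the union of the exceptional sets of rotation numbers.
\end{proof}

\section{Conclusions}\label{sec:conclu}

For typical twist maps, and in particular around a typically perturbed vortex, the distinction between classical and generalized quasi-periodic motions is a distinction between zero and positive Lyapunov exponent. Apart from the set $\cE$, it can be decided from the periodic orbits.

The restriction to typical maps cannot be removed in the regularity considered here. Herman \cite{He} constructed $\cC^2$ twist maps with Denjoy dynamics on an invariant curve. Adding a potential in a gap, as in Step 2, gives a Cantor set with zero exponent and no invariant curve with its rotation number. For related examples, in which the curve is also removed without changing the dynamics on the Cantor set, see \cite{JD}.

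Three questions remain open. We do not know whether $\cE$ is typically empty; the bound $1/2$ comes from comparing \eqref{maximal} with the number of cells. Our argument gives no smoothness of the curves in case (C). Finally, the theorem does not apply to the one-parameter standard family itself, since the derivative of its potential need not have a constant sign on the Cantor set.

\appendix
\section{Appendix}

The next lemma combines two standard tools, the ground state representation and the IMS localization formula.

\begin{lemma}\label{app}
Let $\cH$ be an operator of the form \eqref{jacobi} with bounded coefficients and $0<b_i\le b$, and let $L\ge4$. Suppose that on every window of length $L$ there is a sequence $\varphi$ with $0\le\varphi\le M$ and $\cH\varphi\ge1$ at the interior sites. Then
\[
\cH\ge M^{-1}-CbL^{-2}\quad\mbox{on }\ell^2(\ZZ),
\]
where $C$ is an absolute constant.
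\end{lemma}

\begin{proof}
For sequences $t,\varphi$ with $t$ finitely supported, expanding both sides gives
\begin{equation}\label{gs}
\langle\cH(t\varphi),t\varphi\rangle=\sum_it_i^2\varphi_i(\cH\varphi)_i+\sum_ib_i\varphi_i\varphi_{i+1}(t_{i+1}-t_i)^2 .
\end{equation}
The sequence $\varphi$ of the statement is positive at the interior sites, because $d_i\varphi_i\ge1$ there. If $\xi$ is supported on these sites, we write $\xi=t\varphi$ and obtain
\begin{equation}\label{loc}
\langle\cH\xi,\xi\rangle\ge\sum_i\xi_i^2/\varphi_i\ge M^{-1}\|\xi\|^2 .
\end{equation}

Let $\tau$ be a tent function supported in $[1,L-1]$, with $\sum\tau_i^2=1$ and $\sum(\tau_{i+1}-\tau_i)^2\le CL^{-2}$. Denote its translates by $\tau^j$. For any finitely supported $\xi$, we apply \eqref{gs} with $t=\tau^j$ and $\varphi=\xi$, and sum over $j$:
\[
\sum_j\langle\cH(\tau^j\xi),\tau^j\xi\rangle\le\langle\cH\xi,\xi\rangle+CbL^{-2}\|\xi\|^2 .
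\]
By \eqref{loc}, the left hand side is at least $M^{-1}\|\xi\|^2$.
\end{proof}

\end{document}
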